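# A rationality theorem for pseudo-effective thresholds, and the birational models of Fano manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth complex projective variety, and let $b(X)$ be the sum of its even Betti numbers. We show that the pseudo-effective threshold of an ample line bundle on $X$ has numerator at most $b(X)$. This is sharp for projective space. It yields a cone theorem for movable curves with integral generators of anticanonical degree at most $b(X)$. It also bounds the index and the volume of the Mori fibres of $X$ in terms of $b(X)$. For a Fano manifold we obtain singly exponential bounds on all its rational contractions and fixed divisors, and uniform effective birationality for all big line bundles. The proof compares a positivity property of point descendants with the Newton polygon of the quantum differential equation.

## 1. Introduction

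In [BR] Belmans and Reineke describe four Fano fourfolds of large Picard rank through their contractions. For these quiver moduli the contractions can be read off from walls, which are cut out by small dimension vectors. Rational contractions and fixed divisors also drive the classification of arbitrary Fano fourfolds of large Picard rank [Cas], where no such description is available. One is led to ask how complicated the walls of the effective cone of a Fano manifold can be, and how large the varieties behind them are.

For the nef cone, Mori's cone theorem gives the answer: the walls are cut out by curves of anticanonical degree at most $n+1$, where $n$ is the dimension. The analogous structure theorem for the effective cone was proposed by Batyrev [Bat] and developed in [BCHM, Ara, Leh]. It gives no bound on the degrees of *integral* classes defining the walls.

Such a bound follows from Birkar's boundedness theorem [Bir], as in Di Cerbo's proof of Fujita's spectrum conjecture [DC]. That route passes through all terminal Fano varieties, whose index and volume can be doubly exponential in $n$ [Kas].

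We show that the walls are controlled by topology. For a smooth complex projective variety $X$ put
$$b(X)=\sum_p b_{2p}(X).$$
If $K_X$ is not pseudo-effective and $L$ is ample, put
$$a(L)=\min\{a>0\mid K_X+aL\text{ is pseudo-effective}\}.$$

**Theorem A.** *Assume that $K_X$ is not pseudo-effective. Let $L$ be an ample line bundle, or more generally an ample $\mathbb Q$-divisor having integral degree on every curve. Then $a(L)=p/q$ for positive integers $p,q$ with $p\le b(X)$.*

Equality holds for $\mathcal O(1)$ on $\mathbb P^n$. Write $\operatorname{Mov}(X)\subset N_1(X)_{\mathbb R}$ for the cone of movable curves, the dual of the pseudo-effective cone.

**Theorem B.** *Let $A$ be an ample $\mathbb Q$-divisor such that $K_X+A$ is pseudo-effective. Then the face $\operatorname{Mov}(X)\cap(K_X+A)^\perp$ is polyhedral. Each of its extremal rays contains the class $\gamma$ of an integral $1$-cycle with*
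$$0<-K_X\cdot\gamma\le b(X).$$
*If $X$ is Fano, this holds for all of $\operatorname{Mov}(X)$.*

For the fourfolds of [BR] the bound is $25$, $31$, $31$ and $38$. Even for toric Fano manifolds it cannot be replaced by a polynomial in $n$, see Remark 10.

**Theorem C.** *Let $\varphi\colon X\dashrightarrow Y$ be a birational contraction to a normal $\mathbb Q$-factorial projective variety. Let $g\colon Y\to B$ be a contraction, with general fibre $F$ of dimension $f\ge1$, where $B$ may be a point. Assume one of the following:*

1. *$X$ is Fano;*
2. *$g$ is the Mori fibre space ending a $K_X$-minimal model program with scaling of an ample $\mathbb Q$-divisor;*
3. *$B$ is a point, $Y$ is a terminal Fano variety, and $\varphi$ is a resolution of singularities.*

*Then*
$$\operatorname{vol}(-K_F)\le\big(f(f+1)\,b(X)\big)^f .$$
*Moreover, if $-K_Y\equiv qD$ over $B$ for a Weil divisor $D$ and $q>0$, then $q\le b(X)$.*

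**Corollary D.** *Let $X$ be a Fano manifold of dimension $n\ge2$, and put $b=b(X)$.*

1. *For every big line bundle $L$, the class $K_X+bL$ is pseudo-effective, and $|mL|$ is birational for all $m\ge2n^2b$.*
2. *Every fixed prime divisor $E$ satisfies $(-K_X)^{n-1}\cdot E\le(n-1)\big(n(n+1)b\big)^n$.*
3. *We have $b\le(n+1)^{14n^2}$. Hence all the bounds above are at most $\exp(O(n^3\log n))$.*

In particular, for large $n$ the terminal Fano varieties of doubly exponential index in [Kas] are not birational contractions of any Fano manifold. Our results do not settle the related question of whether the Picard rank of a Fano manifold is polynomial in $n$.

**Earlier work.** The main external input is Xu's recent theorem on free rational curves in singular Fano varieties [Xu], which follows work of Jovinelly, Lehmann and Riedl [JLR].

Positivity of point descendants on classes of free curves appears in [Wu]. We believe that it is also behind the proof of the generalized Mukai conjecture [OAI]. We prove the version needed here, which allows arbitrary $X$ and multiple covers. The method is Givental's localization on graph spaces [Giv], in the based form used by Braverman [Bra].

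Bounding the minimal model program by Betti numbers was studied for threefolds by Cascini and Tasin [CT]. Part (3) of Corollary D is auxiliary, and serves to express our bounds in terms of $n$.

**Structure of the paper.** Section 2 collects the tools. In Section 3 we prove positivity of point descendants, and in Section 4 we deduce Theorems A and B. Theorem C is proved in Section 5, and Corollary D in Section 6.

## 2. A toolkit

Throughout, $X$ is a smooth complex projective variety of dimension $n$. We write $b=b(X)$ and $d(\beta)=-K_X\cdot\beta$.

### 2.1. Free curves

A non-constant morphism $h$ from $\mathbb P^1$ to a smooth variety $V$ is *free* if $h^*T_V$ is nef, and *very free* if $h^*T_V$ is ample. We use the following facts from [Kol, II.3].

- The class of a free curve on $X$ is movable, and has anticanonical degree at least $2$.
- A general deformation of a free curve avoids any given closed subset of codimension at least $2$.
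- The non-free rational curves of bounded degree on $X$ lie in a proper closed subset.

**Theorem 1** ([Xu, Theorem 1.1] and its corollary; see also [JLR, §5]). *The smooth locus of a klt Fano variety contains a very free rational curve.*

The same holds for a $\mathbb Q$-Gorenstein variety $F$ of Fano type. Indeed, $F$ has a birational contraction to its anticanonical model, which is a klt Fano variety [BCHM, CG]. The inverse map is an open immersion away from codimension $2$.

**Lemma 2.** *If $K_X$ is not pseudo-effective and $L$ is an ample $\mathbb Q$-divisor, there is a free curve $C$ on $X$ with $(K_X+a(L)L)\cdot C=0$.*

*Proof.* By [BCHM, Corollary 1.3.3], see also [Ara], the minimal model program with scaling of $L$ ends with a Mori fibre space $Y\to B$ such that $K_Y+a(L)L_Y$ is numerically trivial over $B$. Its general fibre $F$ is a terminal Fano variety.

The map $Y\dashrightarrow X$ is an open immersion away from a subset of codimension at least $2$, and this subset has codimension at least $2$ in $F$. By Theorem 1 there is a free curve in the smooth locus of $F$ which avoids it. The normal bundle of $F$ is trivial, so this curve is free on $X$. ∎

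### 2.2. Point descendants

We use genus zero Gromov–Witten invariants, with the string equation, the divisor equation and the topological recursion relation [CK, Chapter 10]. Write $\mathrm{pt}$ for the class of a point. For $\beta\in H_2(X,\mathbb Z)$ with $d(\beta)\ge2$ put
$$I_\beta=\langle\psi^{d(\beta)-2}\,\mathrm{pt}\rangle_{0,1,\beta}.$$

Fix $L$ as in Theorem A. For $m\ge2$ define
$$P_m(t)=\sum_{d(\beta)=m}I_\beta\,t^{L\cdot\beta}\in\mathbb C[[t]].$$
This makes sense because only finitely many effective classes have a given $L$-degree.

**Lemma 3.** *There are polynomials $c_0,\dots,c_b\in\mathbb C((t))[s]$, not all zero, such that*
$$\sum_{i=0}^b c_i(m)\,P_{m+i}=0\qquad\text{for all }m\ge2. \tag{1}$$

*Proof.* Let $W=H^{\mathrm{ev}}(X,\mathbb C)\otimes\mathbb C((t))$, a vector space of dimension $b$. Let $*$ be the small quantum product on $W$, with the class $\beta$ weighted by $t^{L\cdot\beta}$. For $m\ge1$ define a linear form on $W$ by
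$$\lambda_m(\alpha)=\sum_{\beta\ne0}\langle\alpha,\psi^{m-1}\mathrm{pt}\rangle_{0,2,\beta}\,t^{L\cdot\beta}.$$
For $\alpha\in H^{2p}(X)$ only the classes with $d(\beta)=m+p$ contribute. The string equation gives $\lambda_m(1)=P_m$ for $m\ge2$.

For $m\ge2$ and $\alpha\in H^{2p}(X)$ we compute
$$\sum_{\beta}\langle-K_X,\alpha,\psi^{m-1}\mathrm{pt}\rangle_{0,3,\beta}\,t^{L\cdot\beta}$$
in two ways. Since $K_X\cup\mathrm{pt}=0$, the divisor equation gives $(m+p)\lambda_m(\alpha)$. The topological recursion relation gives $\lambda_{m-1}((-K_X)*\alpha)$. Hence $\lambda_m=\lambda_{m-1}\circ T(m)$, where
$$T(s)\alpha=\frac{(-K_X)*\alpha}{s+p}\qquad\text{for }\alpha\in H^{2p}(X).$$

Put $v_0(s)=1$ and $v_i(s)=T(s+1)\cdots T(s+i)(1)$. Then $P_{m+i}=\lambda_m(v_i(m))$. The $b+1$ vectors $v_0,\dots,v_b$ are linearly dependent over $\mathbb C((t))(s)$. Clear denominators in a relation, put $s=m$, and apply $\lambda_m$. ∎

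## 3. Positivity of point descendants

### 3.1. The based graph space

Fix an embedding $X\subset\mathbb P^N$, a point $x\in X$, and a vector $\tilde x\in\mathbb C^{N+1}$ representing it. Let $\beta$ be an effective class, of degree $e$ in $\mathbb P^N$, with $d=d(\beta)\ge2$.

A stable map in $\overline M_{0,0}(X\times\mathbb P^1,(\beta,1))$ consists of the graph of a morphism $h\colon\mathbb P^1\to X$, together with non-constant trees of rational curves attached over finitely many points $z\in\mathbb P^1$. On the open substack with no tree over $\infty$ we can evaluate at $\infty$. Let $G$ be the fibre of this evaluation over $x$. Gysin pullback gives a virtual class $[G]^{\mathrm{vir}}$ of dimension $d$. It is equivariant for the action of $\mathbb C^*$ scaling the coordinate $u$ of $\mathbb P^1$.

Let $\mathbb A$ be the affine space of $\mathbb C^{N+1}$-valued polynomials in $u$ with leading term $\tilde xu^e$. Givental's morphism [Giv], see also [CK, Chapter 11], restricts to a proper equivariant morphism
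$$\pi\colon G\to\mathbb A .$$
It sends a stable map to $\tilde h(u)\prod_z(u-z)^{e_z}$. Here $\tilde h$ is the coprime polynomial representative of $h$ with leading coefficient $\tilde x$, and $e_z$ is the degree of the tree over $z$.

The action contracts $\mathbb A$ to the point $\tilde xu^e$. The open subset $G^\circ\subset G$ of maps without trees is the scheme of morphisms $h$ of class $\beta$ with $h(\infty)=x$. The morphism $\pi$ embeds it in $\mathbb A$, and $\pi^{-1}(\pi(G^\circ))=G^\circ$.

Let $\Lambda\subsetneq X$ be a closed subset containing all non-free rational curves of degree at most $e$. From now on $x$ is general. Thus $x\notin\Lambda$, and $G^\circ$ is non-empty exactly when $\beta$ is the class of a free morphism.

Every $h$ occurring in $G$ is now free or constant. Therefore $H^1(h^*T_X(-1))=0$, and those $h$ of a given class $\beta_0$ form a smooth scheme of dimension $d(\beta_0)$.

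### 3.2. The positivity statement

**Proposition 4.** *Let $A$ be an ample $\mathbb R$-divisor with $K_X+A$ pseudo-effective. Let $\beta$ be an effective class with $d(\beta)\ge2$ and $(K_X+A)\cdot\beta\le0$. Then $I_\beta\ge0$, and $I_\beta>0$ if and only if $\beta$ is the class of a free morphism $\mathbb P^1\to X$.*

*Proof.* We first show that
$$\dim\pi(G\setminus G^\circ)<d. \tag{2}$$
Consider a point of $G\setminus G^\circ$, with $h$ of class $\beta_0$. Let $r$ be the number of points $z$ which carry a tree and satisfy $h(z)\notin\Lambda$. Each of these $r$ trees has a non-constant component through $h(z)$, and that component is free. Let $\beta_1,\dots,\beta_r$ be the classes of such components, and put $\beta'=\beta_0+\dots+\beta_r$. Then $\beta'$ is movable and $\beta-\beta'$ is effective, so
$$d(\beta')\le A\cdot\beta'\le A\cdot\beta\le d. \tag{3}$$

The remaining trees lie over $h^{-1}(\Lambda)$, which is finite since $h(\infty)\notin\Lambda$. There are finitely many possibilities for the discrete data. For each of them, the image in $\mathbb A$ depends only on $h$ and on the positions of the trees. Its dimension is therefore at most
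$$d(\beta_0)+r\le d(\beta')-r.$$
If $r>0$ this is less than $d$ by (3). If $r=0$, then $\beta-\beta'$ is a non-zero effective class, so the middle inequality in (3) is strict. This proves (2).

On $G^\circ$ the virtual class is the fundamental class. By (2) we get an equality of equivariant classes
$$\pi_*[G]^{\mathrm{vir}}=\sum_j[Z_j],$$
where the $Z_j$ are the closures of the components of $\pi(G^\circ)$.

We now localize both sides [GP]. Let $\hbar$ be the weight of $T_0\mathbb P^1$. The fixed locus in $G$ consists of the maps with $h$ constant and a single tree over $0$. It is the fibre over $x$ of $\overline M_{0,1}(X,\beta)\to X$, and its virtual normal bundle has Euler class $\hbar(\hbar-\psi)$. The localized integral of $1$ over $[G]^{\mathrm{vir}}$ is thus
$$\Big\langle\frac{\mathrm{pt}}{\hbar(\hbar-\psi)}\Big\rangle_{0,1,\beta}=\frac{I_\beta}{\hbar^d}.$$

The tangent weights of $\mathbb A$ are positive multiples of $\hbar$. So each $Z_j$ is the spectrum of a positively graded domain of dimension $d$, with Hilbert series $\operatorname{Hilb}_j$. It contributes $\epsilon_j/\hbar^d$, where
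$$\epsilon_j=\lim_{\tau\to1^-}(1-\tau)^d\operatorname{Hilb}_j(\tau)>0.$$
Hence $I_\beta=\sum_j\epsilon_j$, which is positive exactly when $G^\circ\ne\emptyset$. ∎

## 4. The rationality theorem and the cone theorem

### 4.1. The threshold

*Proof of Theorem A.* Put $a=a(L)$. Let $\beta$ be an effective class with $d(\beta)=m\ge2$ and $L\cdot\beta\le m/a$. Proposition 4 applies with $A=aL$, so $I_\beta\ge0$. If $I_\beta\neq0$, then $\beta$ is movable, which forces $L\cdot\beta=m/a$. It follows that
$$\operatorname{ord}_tP_m\ge m/a. \tag{4}$$

Let $C$ be the free curve of Lemma 2. Its multiple covers are free as well. No cancellation can occur in order $m/a$, so equality holds in (4) whenever $m$ is a positive multiple of $d(C)$.

Now consider the recurrence (1). For each $i$ with $c_i\ne0$, let $\delta_i\in\mathbb Z$ be the least $t$-adic order of a coefficient of $c_i$. Then $\operatorname{ord}_tc_i(m)=\delta_i$ for all large integers $m$.

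Suppose that the minimum of $\delta_i+i/a$ is attained at a single index $i_0$. Choose a large $m$ such that $d(C)$ divides $m+i_0$. The term of index $i_0$ in (1) then has order exactly $\delta_{i_0}+(m+i_0)/a$. By (4) all the other terms have larger order, which contradicts (1).

So there are indices $0\le i<j\le b$ with $\delta_i+i/a=\delta_j+j/a$. This gives
$$a=\frac{j-i}{\delta_i-\delta_j}.\qquad∎$$

### 4.2. The cone of movable curves

Assume that $K_X$ is not pseudo-effective. Let $\Gamma\subset N_1(X)_{\mathbb R}$ be the lattice of classes of integral $1$-cycles, and let $\Gamma^\vee\subset N^1(X)_{\mathbb Q}$ be its dual. Put
$$S=\{\gamma\in\operatorname{Mov}(X)\mid d(\gamma)=1\}.$$
An ample class $L$ attains its minimum on $S$ along a non-empty compact convex set $S(L)$, and this minimum is $\phi(L)=1/a(L)$. For ample $L\in\Gamma^\vee$, Theorem A says that $\phi(L)$ has denominator at most $b$.

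**Lemma 5.** *Let $L,\ell\in\Gamma^\vee$, with $L$ ample. For all large integers $M$, the set $S(ML+\ell)$ is the subset of $S(L)$ on which $\ell$ is minimal. This minimal value is rational, with denominator at most $b$.*

*Proof.* For large $M$ the class $ML+\ell$ is ample. Consider
$$\eta_M=\phi(ML+\ell)-M\phi(L)=\min_{\gamma\in S}\big(M(L\cdot\gamma-\phi(L))+\ell\cdot\gamma\big).$$
This sequence is non-decreasing, is bounded above by $\min_{S(L)}\ell$, and lies in $\frac1{b!}\mathbb Z$. So it is constant from some $M_0$ on.

Let $M>M_0$ and $\gamma\in S(ML+\ell)$. Then
$$\eta_M\ge\eta_{M_0}+(M-M_0)(L\cdot\gamma-\phi(L)),$$
so $\gamma\in S(L)$. This proves the first claim, and shows that $\eta_M=\min_{S(L)}\ell$. For the second claim take $M$ divisible by $b!$, so that $M\phi(L)$ is an integer. ∎

**Proposition 6.** *For ample $L\in\Gamma^\vee$ the set $S(L)$ is a polytope. For each vertex $\gamma$ there is an integer $1\le k\le b$ with $k\gamma\in\Gamma$, and the ray through $\gamma$ contains the class of a free curve.*

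*Proof.* Call $\gamma\in S(L)$ *special* if $S(L')=\{\gamma\}$ for some ample $L'\in\Gamma^\vee$.

Let $\gamma$ be special. By Lemma 2 its ray contains the class of a free curve. By Lemma 5 the number $\ell\cdot\gamma$ has denominator at most $b$ for every $\ell\in\Gamma^\vee$, so $\gamma$ is rational. Let $k\gamma$ be the primitive vector of $\Gamma$ on its ray. Then $k=d(k\gamma)$ is an integer. Choosing $\ell$ with $\ell\cdot k\gamma=1$ shows that $k\le b$.

Since $S(L)$ is compact, there are only finitely many special points. Given $\ell\in\Gamma^\vee$, apply Lemma 5 first to $\ell$, and then successively to the elements of a basis of $\Gamma^\vee$. This produces a special point at which $\ell$ attains its minimum on $S(L)$. Hence $S(L)$ is the convex hull of the special points. ∎

*Proof of Theorem B.* We may assume that the face is non-zero. Its non-zero elements satisfy $d(\gamma)=A\cdot\gamma>0$. So $K_X$ is not pseudo-effective, and the face is the cone over $S(L)$, for any positive multiple $L\in\Gamma^\vee$ of $A$. Now apply Proposition 6. If $X$ is Fano, take $A=-K_X$. ∎

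## 5. Birational models

We prove Theorem C, and keep its notation. The fibre $F$ is of Fano type. This is clear in cases (2) and (3). In case (1) it holds because birational contractions preserve Fano type [PS, Lemma 2.8].

Let $U\subset X$ be the open set on which $\varphi$ is an open immersion and $g\circ\varphi$ is smooth. Let $\mathcal F\subset T_X$ be the saturated subsheaf extending $T_{U/B}$. Let $\Phi$ be the face of $\operatorname{Mov}(X)$ orthogonal to all prime divisors which are $\varphi$-exceptional or do not dominate $B$. Every prime divisor in $X\setminus U$ is of one of these two kinds.

**Lemma 7.** *The cone $\Phi$ is generated by finitely many integral classes of anticanonical degree at most $b$. Each of them is proportional to the class of a free curve in a general fibre of $U\to B$.*

*Proof.* We find an ample $\mathbb Q$-divisor $A$ such that $K_X+A$ is pseudo-effective and vanishes on $\Phi$.

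- In case (1) take $A=-K_X$.
- In case (2) take $A=a(L)L$, where $L$ is the scaling divisor. Up to exceptional divisors, $K_X+A$ is pulled back from $B$.
- In case (3) choose an effective exceptional divisor $E$ with $-E$ relatively ample, and take $A=-\varphi^*K_Y-\epsilon E$ for a small rational $\epsilon>0$. Since $Y$ is terminal, $K_X+A$ is effective and exceptional.

By Proposition 6 each extremal ray of $\Phi$ contains an integral class of degree at most $b$, and also a free curve. A general deformation of this curve misses $X\setminus U$. It is contracted to a point of $B$, because it has degree zero on the pullback of an ample divisor. ∎

We call these integral classes the *generators* of $\Phi$. By Theorem 1 a general fibre of $U\to B$ contains a curve which is very free in that fibre. Its class lies in $\Phi$, so $\Phi\neq0$.

For a coherent sheaf $\mathcal Q$ write $\deg_\gamma\mathcal Q=c_1(\mathcal Q)\cdot\gamma$.

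**Lemma 8.** *There is an integral class $\gamma\in\Phi$ with $d(\gamma)\le fb$ such that $\deg_\gamma\mathcal Q\ge1$ for every non-zero torsion-free quotient $\mathcal Q$ of $\mathcal F$.*

*Proof.* Let $C$ be a free curve as in Lemma 7. The bundle $T_X|_C$ is globally generated and $(T_X/\mathcal F)|_C$ is trivial, so $\mathcal F|_C$ is a direct summand of $T_X|_C$. In particular it is nef. We can move $C$ off the singular locus of any given torsion-free sheaf, and torsion sheaves have effective first Chern class. Hence every quotient of $\mathcal F$ has non-negative degree on $\Phi$.

A non-zero torsion-free quotient has positive degree on a general very free curve in a general fibre. It therefore has positive degree on some generator.

For $\gamma\in\Phi$, call a saturated subsheaf $\mathcal G\subset\mathcal F$ *$\gamma$-null* if $\deg_\gamma(\mathcal F/\mathcal G)=0$. The exact sequence
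$$0\to\mathcal F/(\mathcal G\cap\mathcal G')\to\mathcal F/\mathcal G\oplus\mathcal F/\mathcal G'\to\mathcal F/(\mathcal G+\mathcal G')\to0$$
shows that the $\gamma$-null subsheaves are closed under intersection. So there is a smallest one, $\mathcal G_\gamma$.

If $\mathcal G_\gamma\ne\mathcal F$, choose a generator $\gamma'$ with $\deg_{\gamma'}(\mathcal F/\mathcal G_\gamma)>0$. Every $(\gamma+\gamma')$-null subsheaf is $\gamma$-null, and $\mathcal G_\gamma$ is not $(\gamma+\gamma')$-null. Thus $\mathcal G_{\gamma+\gamma'}$ has larger rank than $\mathcal G_\gamma$. Starting from $\gamma=0$, we reach $\mathcal G_\gamma=\mathcal F$ after adding at most $f$ generators. The degrees in question are then positive integers. ∎

*Proof of Theorem C.* Suppose that $-K_Y\equiv qD$ over $B$, and let $D_X$ be the strict transform of $D$. By Lemma 7 any generator $\gamma$ satisfies $d(\gamma)=q\,(D_X\cdot\gamma)$. As $D_X\cdot\gamma$ is a positive integer, we get $q\le b$.

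Now take $\gamma$ as in Lemma 8. Every non-zero subsheaf of $\mathcal F^\vee$ has $\gamma$-slope at most $-1/f$. Maximal slopes with respect to a movable class are additive under reflexive tensor products [CP, GKP]. Since $\gamma$ vanishes on the divisors outside $U$, degrees are well defined for coherent sheaves on $U$. It follows that every non-zero subsheaf of $\operatorname{Sym}^j\Omega_{U/B}$ has slope at most $-j/f$.

Let $m$ be sufficiently divisible, and let $\mathcal L$ be the twist of $-mK_Y$ by the pullback of a sufficiently ample line bundle on $B$. Choose a subspace $V\subset H^0(Y,\mathcal L)$ which restricts isomorphically onto $H^0(F,-mK_F)$ for general $F$. On $U$ we have $\deg_\gamma\mathcal L=m\,d(\gamma)$.

Filter $V\otimes\mathcal O_U$ by the kernels of the maps to the relative jet bundles of $\mathcal L$ over $B$. This filtration ends in zero. Its $j$-th graded piece, of rank $r_j$ say, embeds in $\operatorname{Sym}^j\Omega_{U/B}\otimes\mathcal L$. The degrees of the graded pieces add up to zero, so
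$$0\le\sum_jr_j\Big(m\,d(\gamma)-\frac jf\Big),\qquad\text{and hence}\qquad\frac{\sum_jjr_j}{\sum_jr_j}\le mf^2b. \tag{5}$$

On the other hand $r_j\le\binom{j+f-1}{f-1}$, and
$$\sum_jr_j=\operatorname{vol}(-K_F)\frac{m^f}{f!}+o(m^f).$$
The mean in (5) is smallest when the low values of $j$ are filled first. It is therefore at least
$$\frac f{f+1}\operatorname{vol}(-K_F)^{1/f}\,m-o(m).$$
Letting $m\to\infty$ gives $\operatorname{vol}(-K_F)^{1/f}\le f(f+1)b$. ∎

## 6. Fano manifolds

In this section $X$ is Fano of dimension $n\ge2$, and $H=-K_X$.

### 6.1. Big and fixed divisors

*Proof of Corollary D(1).* Each generator $\gamma$ from Theorem B satisfies $L\cdot\gamma\ge1\ge H\cdot\gamma/b$. So $K_X+bL$ is pseudo-effective. As $X$ is a Mori dream space [BCHM], this class is $\mathbb Q$-linearly equivalent to an effective divisor. Write
$$mL-K_X=\frac mb(K_X+bL)+\Big(\frac mb+1\Big)H.$$
The Seshadri constant of $H$ at a very general point is at least $1/n$ [EKL]. For $m\ge2n^2b$ the second summand thus has Seshadri constant greater than $2n$ at such points. By Nadel vanishing, $|mL|$ separates two very general points. ∎

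*Proof of Corollary D(2).* Let $\mu\colon X'\to X$ be a resolution on which the strict transform $E'$ of $E$ is smooth. By Kawamata–Viehweg vanishing, $h^0(E',K_{E'}+j\mu^*H)$ is a polynomial of degree $n-1$ in $j\ge1$. So it is non-zero for some $1\le j\le n$.

Since $H^1(X',K_{X'}+j\mu^*H)=0$, a non-zero section lifts to $K_{X'}+E'+j\mu^*H$. This gives a section of $E+(j-1)H$ on $X$ which does not vanish along $E$. Hence $E$ is not contained in the augmented base locus of $H+tE$ for $0\le t<1/(n-1)$.

On this interval the derivative of $\operatorname{vol}(H+tE)$ is $n\operatorname{vol}_{X|E}(H+tE)$, and the $(n-1)$-th root of the restricted volume is concave [BFJ, LM]. Therefore
$$\operatorname{vol}\Big(H+\frac E{n-1}\Big)\ge n\,(H^{n-1}\cdot E)\int_0^{1/(n-1)}\big(1-(n-1)t\big)^{n-1}dt=\frac{H^{n-1}\cdot E}{n-1}.$$

A fixed prime divisor on a Mori dream space is exceptional for a birational contraction to some $\mathbb Q$-factorial $Y$. The left-hand side is at most $\operatorname{vol}(-K_Y)$, and Theorem C applies. ∎

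### 6.2. Betti numbers

We bound the degree of $X$ by means of connecting chains of rational curves, as in [KMM]. The graph space provides short ones.

**Lemma 9.** *Two general points of $X$ lie on a connected union of rational curves of total anticanonical degree at most $2n$.*

*Proof.* As $X$ is rationally connected [KMM], there is a morphism $\mathbb P^1\to X$ along which all summands of $T_X$ have degree at least $2$. We use Section 3.1 for its class $\beta$. For general $y_0,y_1\in X$, the maps $h\in G^\circ$ with $h(0)=y_0$ and $h(1)=y_1$ contain an irreducible family $M$ of dimension $d-2n$.

Let $\mathcal M\subset G\times\mathbb A^1$ be the closure of the set of pairs $(h(u/s),s)$ with $h\in M$ and $s\ne0$. Its image in $\mathbb A\times\mathbb A^1$ is closed and irreducible, of dimension $d-2n+1$. The fibre of this image over $s=0$ contains $\tilde xu^e$, so it has dimension $d-2n$.

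Every stable map in $\mathcal M$ with $s=0$ has a tree over $0$ passing through $y_0$ and $y_1$. All trees have positive anticanonical degree. So the maps whose tree over $0$ has anticanonical degree $d_0$ have an image in $\mathbb A$ of dimension at most $d-d_0$. Hence $d_0\le2n$ for one of them. ∎

*Proof of Corollary D(3).* Put $m=n(n+1)(n+2)/2$. Then $A=mH$ is very ample, by [AS] and [Laz, Example 1.8.23]. The bundle $T_X(nA-H)=\Omega_X^{n-1}(nA)$ is globally generated. So $\Omega_X$ is a subbundle of a direct sum of copies of $\mathcal O(nA-H)$.

*The degree.* Let $D\in|kH|$, and let $C$ be an irreducible curve with $H\cdot C\le2n$. Let $\nu$ be the multiplicity of $D$ at a general point of $C$. The $\nu$-jet of the equation of $D$ is a non-zero section of $\operatorname{Sym}^\nu\Omega_X(kH)$ on the normalization of $C$. Over a point $z\in C$ it vanishes to order at least $\operatorname{mult}_zD-\nu$. Hence
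$$\operatorname{mult}_zD-\nu\le2n\big(\nu(nm-1)+k\big).$$
With $\kappa=2n^2m\le(n+1)^5$, this gives
$$\operatorname{mult}_zD+k\le\kappa\,(\operatorname{mult}_{z'}D+k)\qquad\text{for all }z,z'\in C.$$

Fix a general point $y_0$. For any $D$, Lemma 9 joins $y_0$ to a point outside $D$ by at most $2n$ such curves. So $\operatorname{mult}_{y_0}D\le\kappa^{2n}k$. Counting jets at $y_0$ gives
$$H^n\le\kappa^{2n^2}\le(n+1)^{10n^2}.$$

*The topology.* Let $X_j$ be a general $j$-dimensional complete intersection of members of $|A|$. The bundle $\mathcal E=\Omega_{X_j}(2A)$ is globally generated, with $c_1(\mathcal E)=(n+j)A-H$. By [DPS, Corollary 2.6],
$$0\le c_i(\mathcal E)\cdot A^{j-i}\le(2n)^iA^n.$$
Expanding $c_j(\mathcal E(-2A))$ gives $|\chi_{\mathrm{top}}(X_j)|\le(n+1)(2n)^nA^n$.

Let $B_j$ be the total Betti number of $X_j$. The Lefschetz hyperplane theorem and Poincaré duality give $B_j\le|\chi_{\mathrm{top}}(X_j)|+4B_{j-1}$. Since $2nm\le(n+1)^4$, we conclude that
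$$b\le B_n\le4^{n+1}(n+1)(2nm)^nH^n\le(n+1)^{10n^2+6n+3}\le(n+1)^{14n^2}.\qquad∎$$

**Remark 10.** Exponential growth does occur in Theorem B. Let $x_1,y_1,\dots,x_r,y_r$ be a basis of $\mathbb Z^{2r}$. Define $z_1,\dots,z_r$ by
$$x_i+y_i+z_i=2z_{i+1}\quad(i<r),\qquad x_r+y_r+z_r=0.$$
These are the primitive relations of a toric tower of $\mathbb P^2$-bundles. They have degree $1$ or $3$, so the tower is a Fano manifold, with $n=2r$ and $b=3^r$.

Its movable classes are the non-negative relations among the ray generators. The relation
$$z_1+\sum_{i=1}^r2^{i-1}(x_i+y_i)=0$$
is primitive and has minimal support. It is therefore the primitive generator of an extremal ray of the cone of movable curves, and its anticanonical degree is $2^{r+1}-1$.
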